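\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PLoI}{\operatorname{PL}_+(I)}
\newcommand{\PLoS}{\operatorname{PL}_+(S^1)}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Groups with nowhere dense orbits]{Groups of piecewise linear homeomorphisms with nowhere dense orbits and a converse to the ping-pong argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated subgroup of \(\PLoI\) whose orbits are nowhere dense embeds into Thompson's group \(F\). Nothing is assumed about its slopes, its breakpoints or the form of its generators. Since \(F\) has an action of this kind, this characterizes the finitely generated subgroups of \(F\). The proof reverses the ping-pong argument: an invariant family of disjoint intervals forces a finite ping-pong structure to exist. On the circle, we show that a finitely generated piecewise linear group with an exceptional minimal set is semi-conjugate to a subgroup of Thompson's group \(T\), has finitely many orbits of gaps, and has infinite cyclic holonomy at each gap.
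\end{abstract}

\maketitle

\section{Introduction}

The ping-pong argument extracts complete information about a group from finitely many inclusions between sets. Bleak, Brin, Kassabov, Moore and Zaremsky \cite{fast} adapted it to homeomorphisms of the interval. They showed that a \emph{geometrically fast} generating set is governed by a finite diagram, and concluded that the group it generates embeds into Thompson's group \(F\). Fast sets have since produced a chain of subgroups of \(F\) of length \(\varepsilon_0+1\) \cite{complexity}, and the groups generated by irreducible fast sets of bumps have been identified \cite{golan}. In this paper we run the argument backward. Our motivation is the question behind the embedding criterion of \cite{fast}: which finitely generated subgroups of \(\PLoI\), the group of orientation preserving piecewise linear homeomorphisms of \(I=[0,1]\), embed into \(F\)?

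Not all of them do. Lodha \cite{lodha} ruled out the Stein groups \(F_{p,q}\). Hyde and Moore \cite{hyde+moore} ruled out every group which contains an \emph{\(F\)-obstruction}, including Cleary's golden ratio group; see \cite{hsz} for related results on Thompson's group \(V\). An \(F\)-obstruction is a pair of elements which induces a circle map of irrational rotation number, and so it produces orbits which are dense in an interval. The known positive results ask for special generators, as in \cite{fast}, or for special algebraic structure such as solvability \cite{bleak}. We will show that a group can fail to embed only if it has an orbit which is dense in an interval.

An example shows what the remaining groups can look like. Fix real numbers \(\alpha,\beta>0\) with \(\alpha+\beta<1\). Build a Cantor set in \(I\) by repeatedly keeping the initial fraction \(\alpha\) and the final fraction \(\beta\) of each interval. Its points are indexed by binary sequences, so \(F\) acts on it by replacing prefixes. Extending affinely over the gaps gives a copy of \(F\) in \(\PLoI\) with slopes \(\alpha^i\beta^j\). Each orbit either lies in the Cantor set or meets every gap at most once, so all orbits are nowhere dense. Here the arithmetic of the slopes has no effect on the group. Our main result says that this is a general phenomenon.

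\begin{thm}\label{Main}
If \(G\) is a finitely generated subgroup of \(\PLoI\) and every orbit of \(G\) is nowhere dense, then \(G\) embeds into \(F\).
\end{thm}

In fact only the orbits of the breakpoints of the generators need to be nowhere dense. Combining the theorem with the example, we obtain a description of the subgroups of \(F\) in which the number \(2\) plays no role.

\begin{cor}\label{Char}
A finitely generated group embeds into \(F\) if and only if it is isomorphic to a subgroup of \(\PLoI\) whose orbits are nowhere dense.
\end{cor}

In particular these groups have solvable word problem and fall into countably many isomorphism types, although their generators depend on real parameters. Theorem \ref{Main} comes from a statement about actions, which is also valid on the circle.

\begin{thm}\label{Action}
Let \(G\) be a finitely generated subgroup of \(\PLoS\). Let \(\cW\) be a nonempty \(G\)-invariant family of pairwise disjoint open arcs which has finitely many orbits. Then there are a homomorphism \(\rho\) from \(G\) to Thompson's group \(T\), a family \(\cW'\) of pairwise disjoint open arcs with dense union, and an order preserving bijection \(\theta:\cW\to\cW'\) such that
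\[
(xg)\theta=(x\theta)\rho(g)\qquad(x\in\cW,\ g\in G).
\]
The kernel of \(\rho\) is the kernel of the action on \(\cW\). The same holds with \(\PLoI\) and \(F\) in place of \(\PLoS\) and \(T\).
\end{thm}

An \emph{exceptional minimal set} is an invariant Cantor set in which every orbit is dense. Hector asked whether the gaps of such a set always form finitely many orbits in the \(C^2\) setting (see \cite{dkn}). Dippolito \cite{dippolito} conjectured that there is a gap with infinite cyclic holonomy and that the action has a piecewise linear model (see \cite{pingpongII}). For real analytic groups, finiteness was proved by Deroin, Kleptsyn and Navas \cite{dkn}, and semi-conjugacy to a subgroup of \(T\) was proved in \cite{pingpongI,pingpongII}. Those proofs use distortion estimates which fail at a breakpoint. Theorem \ref{Action} gives the piecewise linear counterparts.

\begin{cor}\label{Exceptional}
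Suppose that a finitely generated \(G\leq\PLoS\) has an exceptional minimal set. Then:
\begin{enumerate}
\item the action of \(G\) is semi-conjugate to that of a subgroup of \(T\);
\item the stabilizer of each gap has an infinite cyclic group of germs on the outer side of each of its endpoints;
\item the number of orbits of gaps is at most the total number of breakpoints of the elements of any finite generating set.
\end{enumerate}
\end{cor}

Brin and Sapir conjectured that every subgroup of \(\PLoI\) is elementary amenable or contains \(F\), and stronger conjectures are made in \cite{complexity}. By Theorem \ref{Main}, for groups with nowhere dense orbits these reduce to statements about \(F\) itself. We do not prove those statements, and our method does not apply to an action in which orbits are dense.

Here is the idea of the proof. Suppose that the generators joined the members of \(\cW\) into a rooted tree, and label each member by the first step of its path to the root. This is the analog of the \emph{history} of a point in \cite{fast} and of the cones in \cite{dkn}. The label classes satisfy the ping-pong inclusions for trivial reasons. The difficulty is to show that each class is a \emph{finite} union of convex sets. We obtain this from an inequality which limits the number of scales at which three labels can be seen close together. As in Denjoy's theorem \cite{denjoy}, the analytic input is that logarithms of derivatives have bounded variation. In general there is no such tree, and we first replace the generators by partial maps for which there is one. That step is in the spirit of Gaboriau's independent generators for systems of isometries \cite{gaboriau}, and it ends with a folding procedure of the kind used by Nielsen and Stallings \cite{stallings}.

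Section \ref{DefSec} fixes terminology and restates Theorem \ref{Action} in terms of ordered sets. The partial maps, called \emph{bands}, are introduced in Section \ref{BandSec}, and their relations are removed in Section \ref{CycleSec}. The inequality is proved in Section \ref{IneqSec} and is used in Section \ref{PingPongSec} to obtain the finite ping-pong structure. The results stated above are derived in Section \ref{EmbedSec}.

\section{Cells, heights and other preliminaries}\label{DefSec}

Maps act on the right and logarithms are to the base \(2\). A piecewise linear map has finitely many breakpoints. An \emph{arc} of a circle has two distinct endpoints, which we call left and right according to the orientation. The groups \(F\leq\PLoI\) and \(T\leq\PLoS\) consist of the maps which preserve the dyadic rationals, have dyadic breakpoints, and have slopes which are powers of \(2\). Any two compact intervals with dyadic endpoints are related by a map of this kind \cite[Lemma 4.2]{CFP}.

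Graphs may have multiple edges and edges with equal ends. A \emph{cycle} is a nontrivial closed path with no repeated edge and no repeated vertex other than its ends. A \emph{bridge} is an edge which lies on no cycle.

Suppose that a group \(G\) acts on a cyclically ordered set \(\cW\) and preserves the order. We call the elements of \(\cW\) \emph{cells}. A \emph{step function} on a convex set of cells is a function which is constant on each piece of a finite partition into convex sets. If \(\varphi:\cW\to\R\) and \(g\) is a map defined on some of the cells, then the \emph{increment of \(\varphi\) along \(g\)} is the function \(x\mapsto\varphi(xg)-\varphi(x)\). A \emph{height} is a function \(h:\cW\to\R\) such that:
\begin{itemize}
\item \(\sum_x 2^{h(x)}<\infty\);
\item the increment of \(h\) along each \(g\in G\) is a step function.
\end{itemize}
It is enough to check the second condition on generators. In the setting of Theorem \ref{Action}, the logarithm of length is a height.

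Conversely, given a height \(h\), represent each cell \(x\) by an open interval of length \(|x|=2^{h(x)}\). Arrange these intervals in the given order on a circle so that their union has full measure. Let each \(g\in G\) map each cell affinely onto its image, and extend by continuity. If the increment of \(h\) along \(g\) is constant on a convex set, then \(g\) is affine on the arc which that set fills. We therefore obtain a piecewise linear action of \(G\), which we call the \emph{model} of \(h\). Most of the paper is devoted to the following statement.

\begin{thm}\label{Rational}
Suppose that a finitely generated group acts on a cyclically ordered set with finitely many orbits and admits a height. Then it admits an integer valued height in whose model the length of the circle, and the lengths of all arcs between endpoints of cells, are rational.
\end{thm}

If \(\cW\) is finite we may use the zero function. Until the proof is complete, fix \(G\), a finite generating set \(S\), an infinite \(\cW\) with finitely many orbits, and a height \(h\). We work in the model of \(h\) and identify \(G\) with its image there. Only finitely many cells are longer than any given positive number. A point is \emph{buried} if it is not in the closure of a cell. Cells accumulate at a buried point from both sides.

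\section{Systems of bands}\label{BandSec}

A \emph{band} is an increasing homeomorphism \(a:\dom(a)\to\ran(a)\) between open arcs, whose endpoints lie in no cell, which agrees with an element of \(G\) on each of finitely many pieces. Thus a band maps cells affinely onto cells. The \emph{left end} of \(a\) is the pair formed by the left endpoints of \(\dom(a)\) and \(\ran(a)\). This end is \emph{flanked} if both points are right endpoints of cells, and these cells are then called \emph{flanks} of \(a\). The same terms apply to the right end. We will use three kinds of bands:
\begin{itemize}
\item a \emph{plain} band is affine and has two flanked ends;
\item a \emph{link} has two flanked ends and a single breakpoint, which is buried;
\item a \emph{loop} is affine with slope greater than \(1\), fixes a buried endpoint of its domain, and is flanked at the other end.
\end{itemize}
Links and loops are \emph{special}, and the buried point in their definition is their \emph{center}. The center of the inverse of a special band is the image of its center.

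A \emph{system} is a finite family \(\cA\) of bands of these kinds. Its bands and their formal inverses are its \emph{letters}. The graph \(X(\cA)\) has the cells as vertices, with an edge from \(x\) to \(xa\) for each \(a\in\cA\) and each cell \(x\subseteq\dom(a)\). To \emph{cut} \(a\) along this edge is to remove the closure of \(x\) from its domain. What is left consists of at most two bands of the above kinds, with \(x\) and \(xa\) as new flanks.

For a buried point \(p\), let \(\Sigma^-(p)\) and \(\Sigma^+(p)\) be the groups of left and right slopes at \(p\) of the elements of \(G\) which fix \(p\). They depend only on the orbit of \(p\).

\begin{lemma}\label{Cyclic}
The groups \(\Sigma^\pm(p)\) are cyclic.
\end{lemma}

\begin{proof}
They lie in the finitely generated abelian group generated by the slopes of the elements of \(S\). If \(\Sigma^+(p)\) is not cyclic, it contains multiplicatively independent \(\lambda,\mu<1\). Realize these by \(f,g\in G\) which fix \(p\) and are affine on \([p,p+\epsilon]\), and take a cell \(x\subseteq(p,p+\epsilon/2)\). If \(i,j>0\) and \(\lambda^i\mu^{-j}\) is close enough to \(1\), then the cell \(xf^ig^{-j}\) meets \(x\) without being equal to it. This is impossible. The other side is symmetric.
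\end{proof}

Let \(\cG\) be the groupoid of germs of homeomorphisms at buried points which agree with an element of \(G\) on the left and with a possibly different element on the right. Two buried points are \emph{equivalent} if an affine germ in \(\cG\) takes one to the other. Call \(p\), and its orbit, \emph{resonant} if \(\Sigma^-(p)\cap\Sigma^+(p)\neq\{1\}\). If \(p\) is not resonant, the only affine germ in \(\cG\) which fixes \(p\) is the identity. Any germ in \(\cG\) restricts to a band with two flanked ends.

We now build a system \(\cA_0\) in three stages. Let \(P\) be the finite set of buried breakpoints of elements of \(S\cup S^{-1}\).

First, for each nonresonant orbit which meets \(P\), choose representatives \(p_0,\dots,p_k\) of the equivalence classes in this orbit which meet \(P\). For each \(i>0\), include a link whose germ takes \(p_0\) to \(p_i\). For each side of \(p_0\) on which the group of slopes is nontrivial, include a loop on that side, centered at \(p_0\), whose slope generates the group. These are all of the special bands.

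Second, consider each \(s\in S\) and each buried breakpoint \(p\) of \(s\).
\begin{itemize}
\item If \(p\) is not resonant, include plain bands which take \(p\) and \(ps\) to their representatives. Composing the germ of \(s\) with these bands and with links gives a germ in \(\cG\) fixing \(p_0\). On each side this germ is trivial or a power of a loop. Thus on each side of \(p\), near \(p\), the map \(s\) is given by a word in the letters.
\item If \(p\) is resonant, choose \(\lambda>1\) in \(\Sigma^-(p)\cap\Sigma^+(p)\). Include plain bands \(r\) and \(r'\) of slope \(\lambda\) which fix \(p\) and \(ps\) respectively. Since \(s\) is affine on each side of \(p\), we have \(rs=sr'\) near \(p\).
\end{itemize}

Third, for each \(s\in S\), delete the following from the circle: one closed cell, a closed cell adjacent to each breakpoint of \(s\) which is not buried, and a small closed arc around each buried breakpoint of \(s\) which begins and ends with a cell. Include the restrictions of \(s\) to the remaining arcs, which are plain bands. We take the deleted arcs so small that the descriptions in the second stage hold on them and, in the resonant case, on their images under \(r\). In that case a cell \(x\) of the deleted arc satisfies \(xs=xr^ns(r')^{-n}\), where \(xr^n\) is its first image outside the arc. Hence \(x\) is joined to \(xs\) by a path of edges of plain bands.

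\begin{lemma}\label{Transfer}
The graph \(X(\cA_0)\) has finitely many components. Suppose that the increment of \(\varphi:\cW\to\R\) is zero along each plain band of \(\cA_0\) and is a step function along each special band. Then its increment along each element of \(G\) is a step function.
\end{lemma}

\begin{proof}
Let \(s\in S\). All but finitely many cells \(x\) fall into finitely many convex sets, on each of which \(x\) is joined to \(xs\) either by a fixed word in the letters or by a path of plain edges. Both assertions follow, the first because \(\cW\) has finitely many orbits.
\end{proof}

\section{Removing the cycles from a system of bands}\label{CycleSec}

The \emph{size} of an edge is the length of the shorter of its two cells. Let \(L\) bound the slopes of the letters of \(\cA_0\), and let \(m>0\) be so small that every flank of \(\cA_0\) is longer than \(Lm\). Let \(\cA(m)\) be the result of cutting \(\cA_0\) along its finitely many edges of size at least \(m\). It has the following property.
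\begin{itemize}
\item[(\(\dagger\))] If \(a\) is a letter of \(\cA(m)\), then a flank adjacent to \(\dom(a)\) is longer than each cell of \(\dom(a)\) which is not separated from it by the center of \(a\).
\end{itemize}
Indeed, all cells of \(\dom(a)\) are shorter than \(Lm\), which takes care of the old flanks. A new flank belongs to an edge of size at least \(m\), and this edge has the same slope as the edges in question, whose sizes are less than \(m\).

\begin{lemma}\label{Bridges}
If \(a\) is a special band of \(\cA_0\), then all edges of \(a\) which are sufficiently near its center are bridges of \(X(\cA_0)\).
\end{lemma}

\begin{proof}
Fix \(m\) and put \(X=X(\cA(m))\). Let \(\Phi_0\) consist of the flanks of \(\cA(m)\) and the ends of the edges which were cut. Let \(\Phi\) consist of \(\Phi_0\) and the ends of the bridges of \(X\) which separate two cells of \(\Phi_0\) from each other. Such a bridge lies on every path between the two cells, so \(\Phi\) is finite.

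\begin{claim}
Suppose that \(a\) is a letter of \(\cA(m)\) and that the edge from \(x\) to \(xa\) lies on a cycle of \(X\). Then there is an arc \(U\) with \(x\subseteq U\subseteq\dom(a)\), which does not contain the center of \(a\), and whose left endpoint is the right endpoint of a cell \(y\) with \(|y|>|x|\). Moreover either \(y\in\Phi\), or \(y\subseteq\dom(a)\) and the edge from \(y\) to \(ya\) lies on a cycle of \(X\).
\end{claim}

\begin{proof}
Let \(a_1\cdots a_n\) be the word read around the cycle from \(x\), with \(a_1=a\). Let \(U\supseteq x\) be the largest open arc such that each \(Ua_1\cdots a_{i-1}\) lies in \(\dom(a_i)\) and avoids the center of \(a_i\). The word is affine on \(U\) and maps \(x\) onto itself, so it is the identity on \(U\). Let \(z_i\) be the left endpoint of \(Ua_1\cdots a_{i-1}\). By maximality, some \(z_i\) is the center of \(a_i\) or the left endpoint of \(\dom(a_i)\).

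Suppose that the \(z_i\) are buried. Call the \(i\)th step \emph{central} if \(z_i\) is the center of \(a_i\). There is at least one central step, and every other step has an affine germ at \(z_i\). The steps between two cyclically consecutive central steps therefore compose to an affine germ between two of the chosen representatives of a nonresonant orbit. The representatives must coincide and the germ must be the identity. These steps then form a closed path properly contained in our cycle, so there are none of them. Thus every step is central. The word is now a closed path, without backtracking even cyclically, in the graph whose vertices are \(p_0,\dots,p_k\) and whose edges are the links and the loop, if any, on the right of \(p_0\). It must be a nonzero power of that loop. But such a power fixes no cell.

So the \(z_i\) are not buried. Let \(i\) be the first index and \(j\) the last index for which the left endpoint of the domain is reached. These ends are flanked. At each of the steps
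\[
j+1,\dots,n,1,\dots,i-1
\]
the letter is affine on the union of the image of \(U\), its left endpoint, and the cell on the left of that endpoint. These steps carry a flank of \(a_j\) to a flank of \(a_i\), passing through a cell \(y\) which is adjacent to \(U\) on the left. They preserve the ratio of the lengths of the images of \(y\) and \(x\), so (\(\dagger\)) gives \(|y|>|x|\).

If \(i=1\), then \(y\in\Phi_0\). Otherwise the path just described contains the edge from \(y\) to \(ya\). The path has fewer than \(n\) edges. It repeats no vertex, since by affineness a repetition would force the image of \(x\) to repeat as well. Hence this edge either lies on a cycle or is a bridge separating two cells of \(\Phi_0\).
\end{proof}

Only finitely many cells are longer than \(x\), so repeated use of the claim ends at a cell of \(\Phi\). In particular, if \(a\) is special and \(x\) is on the right of its center, then a cell of \(\Phi\) lies between the center and \(x\). The symmetric statement holds on the left. Thus edges near the center are bridges of \(X\). If such a bridge lies on a cycle of \(X(\cA_0)\), then it separates two cells of \(\Phi_0\) in \(X\), and this happens only finitely often.
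\end{proof}

\begin{prop}\label{Forest}
There are a system \(\cA\) and a finite set of cells, called \emph{roots}, such that:
\begin{enumerate}
\item \(X(\cA)\) is a forest, each of its components contains exactly one root, and every flank is a root;
\item there is at most one loop on each side of each point;
\item\label{Prescribe} given a step function on the domain of each special band of \(\cA\), there is a \(\varphi:\cW\to\R\) which has these as its increments along the special bands, has zero increment along the plain bands, and has a step function as its increment along each element of \(G\).
\end{enumerate}
\end{prop}

\begin{proof}
As \(m\) tends to \(0\), the special bands of \(\cA(m)\) shrink to their centers. Choose \(m\) so that all of their edges are bridges of \(X(\cA_0)\).

Call an open arc a \emph{cylinder} if it is adjacent at each endpoint to a cell which is longer than all cells inside it. Two cylinders are nested or disjoint, since otherwise each would contain one of the cells adjacent to the other. By (\(\dagger\)), the domain and range of each plain band of \(\cA(m)\) are cylinders. An affine band between cylinders maps each cylinder in its domain onto a cylinder.

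Open the circle at a longest cell, which lies in no cylinder. Write \(x\prec y\) if \(y\) is longer than \(x\), or has the same length and lies to the left of \(x\). Each cell is below only finitely many others. A plain band between cylinders which is not an identity map moves all of its cells up or all of them down. Discard the identities, and invert plain bands as necessary so that all of them move cells up.

Suppose that \(a\) and \(b\) are different plain bands with \(\dom(b)\subseteq\dom(a)\). Replace \(b\) by the band \(a^{-1}b:\dom(b)a\to\ran(b)\), which we invert or discard as before. The components of the graph of plain edges do not change. Unless the band is discarded, the greatest cell in its domain strictly increases. The procedure therefore stops, and at that point the plain bands have disjoint domains. There is then no cycle of plain edges, since its least cell would have two edges leading up. The special edges are still bridges, so the whole graph is a forest. By Lemma \ref{Transfer} it has finitely many components.

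Choose a finite set of roots which contains all flanks and meets each component in a nonempty connected set. Cut along every edge which joins two roots, and let \(\cA\) be the result. The first two conclusions hold.

The special edges of \(\cA\) are bridges of \(X(\cA_0)\). So there is a \(\varphi\) with the prescribed increments on these edges and with zero increment on all other edges of \(X(\cA_0)\). The ends of a plain edge of \(\cA\) are joined by a path of such other edges. The remaining assertion is Lemma \ref{Transfer}.
\end{proof}

\section{An inequality for forests of bands}\label{IneqSec}

Fix \(\cA\) and its roots as in Proposition \ref{Forest}. Each cell which is not a root has a \emph{parent}, its neighbor in the direction of the root. Its \emph{type} \(\tau(x)\) is the letter which takes it to its parent. Roots have type \(*\). The \emph{depth} of a cell is its distance from its root. Since each edge joins a child to a parent, we have the following rule.
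\begin{itemize}
\item[(\(\ddagger\))] If \(a\) is a letter and \(x\subseteq\dom(a)\), then exactly one of \(\tau(x)=a\) and \(\tau(xa)=a^{-1}\) holds.
\end{itemize}

Consider a finite sequence of nonnegative numbers, each of which carries a sign. Divide it into maximal blocks of consecutive terms with the same sign. Its \emph{score} is the sum of the maxima of the positive blocks minus the sum of the maxima of the negative blocks.

Let \(A_R\) be the finite set of cells \(x\) such that \(h\geq-R\) at \(x\) and at all of its ancestors. These sets increase to \(\cW\) as \(R\to\infty\). For a letter \(a\), list the cells of \(A_R\) in \(\dom(a)\) from left to right. Give \(x\) the value \(h(x)+R\), with a negative sign if \(\tau(x)=a\) and a positive sign otherwise. Let \(Q_a(R)\) be the score.

\begin{lemma}\label{Score}
For each \(a\in\cA\), the sum \(Q_a(R)+Q_{a^{-1}}(R)\) is bounded above independently of \(R\).
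\end{lemma}

\begin{proof}
List in order the edges \((x,xa)\) which have at least one end in \(A_R\). Call an edge positive if \(x\) is the parent and negative if \(xa\) is the parent. In both cases the parent is in \(A_R\), and the child is in \(A_R\) exactly when its height is at least \(-R\). For \(0\leq t\leq1\), give the edge the value
\[
(1-t)h(x)+th(xa)+R,
\]
and let \(q(t)\) be the score of the subsequence of edges whose value is nonnegative. Then \(q(0)=Q_a(R)\) and \(q(1)=-Q_{a^{-1}}(R)\).

Every positive edge is present at \(t=0\) and every negative edge is present at \(t=1\). So as \(t\) increases, the subsequence changes only by losing a positive term of value \(0\) or by gaining a negative term of value \(0\). The first event can change the score only by merging two negative blocks, and the second only by splitting a positive block. Neither event lowers the score.

Between these finitely many events, \(q\) is continuous and piecewise linear. Its slope is an alternating sum of the numbers \(h(xa)-h(x)\), taken over cells \(x\) in increasing order. This increment changes its value at most once along \(\dom(a)\). If \(c\) bounds its absolute value, the slope is therefore at least \(-2c\). Hence \(q(1)\geq q(0)-2c\).
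\end{proof}

We next compute the same scores one level at a time. Given \(R\) and a real number \(y\), call a cell \(x\) \emph{tall} if \(x\in A_R\) and \(h(x)\geq y\). For each letter, take the number of its positive blocks which contain a tall cell and subtract the number of its negative blocks which do. Let \(D(R,y)\) be the sum of these differences over all letters. Then
\begin{equation}\label{Integral}
\sum_aQ_a(R)=\int_{-R}^\infty D(R,y)\,dy.
\end{equation}

The endpoints of the roots and the centers of the loops will be called \emph{marked points}. Every endpoint of the domain of a letter is marked. Fix \(R_0\) and \(y_0\) such that, when \(R\geq R_0\) and \(y\leq y_0\), every arc between two marked points contains a tall cell. In particular all roots are then tall. From now on \(R\) and \(y\) are in this range.

An \emph{atom} is a pair \(\alpha=(u,v)\) of cyclically consecutive tall cells. It \emph{contains} the points which lie between \(u\) and \(v\), including their facing endpoints. An atom contains at most one marked point. We call it a \emph{root atom} or a \emph{center atom} according to the nature of this point, and \emph{ordinary} if it contains none. Let \(T(\alpha)\) be the set of types of the cells of \(A_R\) from \(u\) to \(v\) inclusive. A letter \emph{spans} \(\alpha\) if its domain contains \(u\), \(v\) and everything between them. For such a letter put
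\[
\epsilon_a(\alpha)=
\begin{cases}
1&\textrm{if }a\in T(\alpha)\setminus\{\tau(u),\tau(v)\},\\
-1&\textrm{if }\tau(u)=\tau(v)=a\textrm{ and }|T(\alpha)|\geq2,\\
0&\textrm{otherwise.}
\end{cases}
\]
Let \(b(\alpha)\) be the number of cells among \(u\) and \(v\) whose type is a letter which does not span \(\alpha\). Finally set
\[
f(\alpha)=\sum_{a\textrm{ spans }\alpha}\epsilon_a(\alpha)-b(\alpha).
\]

\begin{lemma}\label{Count}
\(D(R,y)=2|\cA|+\sum_\alpha f(\alpha)\).
\end{lemma}

\begin{proof}
Fix a letter \(a\). Let \(v_0,\dots,v_k\) be the tall cells of \(\dom(a)\), with signs \(\sigma_0,\dots,\sigma_k\). Count each block at its first tall cell. The cell \(v_0\) contributes \(\sigma_0\). For \(i>0\), the cell \(v_i\) contributes \(\sigma_i\) if the signs from \(v_{i-1}\) to \(v_i\) are not all equal, and contributes \(0\) otherwise. In every case this is
\[
\epsilon_a(v_{i-1},v_i)+(\sigma_i-\sigma_{i-1})/2.
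\]
The total for \(a\) is thus \(\sum\epsilon_a(\alpha)+(\sigma_0+\sigma_k)/2\). The last term is \(1\), reduced by \(1\) if \(\tau(v_0)=a\) and again by \(1\) if \(\tau(v_k)=a\). There are \(2|\cA|\) letters, and these reductions add up to \(\sum_\alpha b(\alpha)\).
\end{proof}

Since \(2|\cA|\) is the number of ends of bands, we can write
\[
D=D_{\mathrm{ord}}+D_{\mathrm{cen}}+D_{\mathrm{root}}.
\]
Here \(D_{\mathrm{ord}}\) is the sum of \(f\) over the ordinary atoms. The term \(D_{\mathrm{cen}}\) is the sum of \(f(\alpha)+l(\alpha)\) over the center atoms, where \(l(\alpha)\in\{1,2\}\) is the number of loops at the center. The term \(D_{\mathrm{root}}\) is the number of flanked ends plus the sum of \(f\) over the root atoms.

A little more terminology is needed for the last of these. Call a root atom \emph{proper} if only one of its two cells is a root, and in that case put \(T'(\alpha)=T(\alpha)\setminus\{*\}\). A letter \emph{emerges} at a proper root atom if it is in \(T'(\alpha)\) but does not span \(\alpha\). Its domain then has an endpoint at the marked point of \(\alpha\). An end of a band \(a\) consists of an endpoint of \(\dom(a)\) and an endpoint of \(\dom(a^{-1})\). Call the end \emph{double} if \(a\) emerges at the first point and \(a^{-1}\) emerges at the second. Let \(d\) be the number of double ends.

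\begin{lemma}\label{Positive}
The following hold:
\begin{enumerate}
\item if \(\alpha\) is ordinary, then \(f(\alpha)=\max(|T(\alpha)|-2,0)\);
\item if \(\alpha\) is a center atom, then \(f(\alpha)+l(\alpha)\geq0\);
\item\label{RootBound} \(D_{\mathrm{root}}\geq\sum(|T'(\alpha)|-1)-d\geq0\), where the sum is over the proper root atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
If \(\alpha\) is ordinary, every element of \(T(\alpha)\) is a letter which spans \(\alpha\), and the formula follows from the definitions.

Let \(\alpha\) be a center atom. If some \(\epsilon_a(\alpha)\) is \(-1\), then there is only one such \(a\) and \(b(\alpha)=0\), so \(f(\alpha)\geq-1\). Otherwise \(f(\alpha)\geq-b(\alpha)\). A cell counted by \(b(\alpha)\) has as its type a loop on its own side of the center, or the inverse of that loop. Hence \(b(\alpha)\leq l(\alpha)\).

A root atom which is not proper consists of two adjacent roots, and there \(f=0\). At a proper one, \(f(\alpha)\) is one less than the number of letters of \(T'(\alpha)\) which span \(\alpha\). That is, \(f(\alpha)\) is \(|T'(\alpha)|-1\) minus the number of letters which emerge at \(\alpha\). Summed over the atoms, the latter number is at most the number of flanked ends plus \(d\). This gives the first inequality in (\ref{RootBound}).

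For the second, let \(w_\alpha\) be the cell of \(A_R\) which is next to the root in \(\alpha\). Suppose that the left end of \(a\) is double, with \(a\) emerging at \(\alpha\) and \(a^{-1}\) at \(\beta\). If \(\tau(w_\alpha)=a\), then the parent \(w_\alpha a\) is in \(A_R\), so \(w_\beta\leq w_\alpha a\) in \(\ran(a)\). If also \(\tau(w_\beta)=a^{-1}\), then likewise \(w_\alpha\leq w_\beta a^{-1}\). Together these give \(w_\beta=w_\alpha a\), contrary to (\(\ddagger\)). Right ends are symmetric. So each double end provides an atom \(\gamma\) and a letter of \(T'(\gamma)\setminus\{\tau(w_\gamma)\}\) which emerges there, and this pair determines the end. Therefore \(d\leq\sum(|T'(\alpha)|-1)\).
\end{proof}

For fixed \(y\), the tall cells and the sets \(T(\alpha)\) do not depend on \(R\) once \(R\) is large. Write \(D(y)\) for the eventual value of \(D(R,y)\). From now on, atoms \emph{at level \(y\)} are taken in this sense: all cells with \(h\geq y\) are tall, and \(T(\alpha)\) records the types of all cells from \(u\) to \(v\).

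\begin{prop}\label{Finite}
The function \(D\) takes nonnegative integer values and
\[
\int_{-\infty}^{y_0}D(y)\,dy<\infty.
\]
In particular \(D(y)=0\) for arbitrarily negative \(y\).
\end{prop}

\begin{proof}
The part of the integral (\ref{Integral}) above \(y_0\) is bounded independently of \(R\), since it involves only finitely many cells. By Lemma \ref{Score}, the part below \(y_0\) is then bounded above. Its integrand is nonnegative by Lemma \ref{Positive}, so Fatou's lemma applies.
\end{proof}

\section{The ping-pong structure of a forest of bands}\label{PingPongSec}

Let \(z\) be a point which lies in no cell. A type \emph{occurs on the right} of \(z\) if every open arc with left endpoint \(z\) meets a cell of that type, and similarly on the left. When \(y\) is sufficiently negative and \(z\) is marked, the atom \(\alpha\) containing \(z\) has as \(T(\alpha)\) exactly the types which occur on either side of \(z\). We first show that there is only one on each side.

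\begin{lemma}\label{RootSide}
Exactly one type occurs on each side of each endpoint of a root.
\end{lemma}

\begin{proof}
Take a sufficiently negative \(y\) with \(D(y)=0\). By Lemma \ref{Positive},
\[
d=\sum(|T'(\alpha)|-1).
\]
Suppose that an end of \(a\) is double. Since \(a^{-1}\) occurs at the endpoint of \(\ran(a)\), rule (\(\ddagger\)) shows that a type other than \(a\) occurs at the corresponding endpoint of \(\dom(a)\), on the inner side. The same is true with \(a\) and \(a^{-1}\) exchanged. So both atoms of a double end have \(|T'|\geq2\), and
\[
2d\leq\sum_{|T'(\alpha)|\geq2}|T'(\alpha)|\leq2\sum(|T'(\alpha)|-1)=2d.
\]
It follows that every atom with \(|T'(\alpha)|\geq2\) has \(|T'(\alpha)|=2\), and that both of its letters emerge at double ends.

Suppose that there is such an atom \(\alpha\), and let \(a\in T'(\alpha)\). The letter \(a\) leads to another atom \(\alpha'\) of the same kind, with \(T'(\alpha')=\{a^{-1},a'\}\) for some \(a'\). By (\(\ddagger\)), a cell of type \(a\) close to the marked point of \(\alpha\) has a parent of type \(a'\) close to the marked point of \(\alpha'\). The map \((\alpha,a)\mapsto(\alpha',a')\) permutes a finite set, so we eventually return to \((\alpha,a)\). The letters used along the way form a word \(w\) which is affine near the marked point and fixes it. Starting with the other letter of \(T'(\alpha)\) gives \(w^{-1}\). One of these two words has slope at most \(1\). A cell of the corresponding type which is close enough to the marked point then has infinitely many ancestors, which is impossible.
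\end{proof}

\begin{lemma}\label{LoopSide}
If \(t\) is a loop with center \(p\), then all cells of \(\dom(t)\) which are sufficiently near \(p\) have type \(t\). Exactly one type occurs on each side of \(p\).
\end{lemma}

\begin{proof}
Say that \(t\) lies on the right of \(p\) and has slope \(\lambda>1\). We work in a right neighborhood of \(p\) in \(\dom(t)\) which contains no marked point. Call a cell there an \emph{exit} if its type is neither \(t\) nor \(t^{-1}\). By (\(\ddagger\)), if \(x\) is an exit then the cells \(xt^{-k}\) have type \(t\) and the cells \(xt^k\) have type \(t^{-1}\), for \(k>0\). So a \(t\)-orbit contains at most one exit. A cell of type \(t^{-1}\) has an exit among its ancestors \(xt^{-k}\), because its depth is finite. Thus in each \(t\)-orbit, all cells near enough to \(p\) have type \(t\). If the first assertion fails, there are exits arbitrarily near \(p\).

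Suppose this is so. The \emph{relative length} of a cell is its length divided by its distance from \(p\), and it is constant on \(t\)-orbits. Fix an orbit \(O\), of relative length \(\delta_0\), and let \(0<\delta<\delta_0/\lambda^2\). Call a cell \emph{wide} if its relative length is at least \(\delta\). There are finitely many orbits of wide cells, so all wide cells near \(p\) have type \(t\). Up to translation by \(t\), there are only finitely many arcs between consecutive wide cells. Hence there are exits \(x\) and \(x'\), as near \(p\) as we wish, and a \(k>0\), such that no wide cell lies between \(x\) and \(x'':=x't^k\).

Let \(r\) be the distance from \(p\) to \(x\). On each side of \(x\) there is a cell of \(O\) whose distance from \(p\) is between \(r/\lambda\) and \(r\lambda\). Suppose that
\[
\delta r\lambda<2^y\leq\delta_0r/\lambda.
\]
At level \(y\), these two cells of \(O\) are tall and every tall cell between them is wide. So \(x\) and \(x''\) lie in one ordinary atom, whose ends have type \(t\). This atom has the three types \(t\), \(t^{-1}\) and \(\tau(x)\), and therefore \(D(y)\geq1\). The integral in Proposition \ref{Finite} is thus at least \(\log(\delta_0/(\delta\lambda^2))\). Since \(\delta\) was arbitrary, this is a contradiction.

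If there is also a loop on the left of \(p\), the second assertion follows by symmetry. Otherwise take a sufficiently negative \(y\) with \(D(y)=0\), and let \(\alpha=(u,v)\) contain \(p\). Then \(\tau(v)=t\) and \(b(\alpha)=l(\alpha)=1\), so every \(\epsilon_a(\alpha)\) is \(0\). Each type which occurs on the left of \(p\) spans \(\alpha\), and hence equals \(\tau(u)\).
\end{proof}

A \emph{run} is either a single root or a maximal convex set of cells which all have the same letter as their type. Runs play the role of the feet in \cite{fast}. The next theorem is the converse to the ping-pong argument referred to in the title.

\begin{thm}\label{Runs}
There are finitely many runs. If \(E\) is a run whose type is a letter \(a\), then \(Ea\) is a union of runs.
\end{thm}

\begin{proof}
Fix a sufficiently negative level \(y\) with \(D(y)=0\). By Lemmas \ref{Positive}, \ref{RootSide} and \ref{LoopSide}, every atom has at most two types. In particular, at most two types occur at any point, counting both sides together. By the last two of these lemmas, one run ends and another begins at each marked point. So the domain of each letter is a union of runs, with a first run and a last run.

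Let \(E\) be a run of type \(a\). By (\(\ddagger\)), the set \(Ea\) is a maximal convex subset of \(\dom(a^{-1})\) which avoids the type \(a^{-1}\). It is therefore a union of runs.

Call \(E\) \emph{initial} or \emph{terminal} if it is the first or last run of \(\dom(a)\), where \(a\) is its own type. By (\(\ddagger\)), each band \(a\) has exactly one initial run and exactly one terminal run among the runs of types \(a^{\pm1}\). Define a map \(\pi\) from runs to runs as follows:
\begin{itemize}
\item if \(E\) is a root, then \(\pi(E)\) is the run just before \(E\);
\item if \(E\) is the terminal run of a band, then \(\pi(E)\) is the run just before the initial run of that band;
\item if \(E\) is any other run, of type \(a\), then \(\pi(E)\) is the last run of \(Ea\).
\end{itemize}
The run in the third case exists. Indeed, \(a^{-1}\) occurs on the right of the right endpoint of \(Ea\) and not on its left, so only one type occurs on its left.

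We claim that \(\pi\) is injective. Let \(z\) be the right endpoint of \(\pi(E)\). If \(z\) is marked, let \(b\) be the type which occurs on its right. If not, we are in the third case, and we let \(b\) be the unique type occurring at \(z\) other than that of \(\pi(E)\). If \(b=*\), then \(E\) is the root which begins at \(z\). If \(\dom(b)\) begins at \(z\), then \(E\) is the terminal run of the corresponding band. Otherwise \(E\) has type \(b^{-1}\), and \(Eb^{-1}\) is the maximal convex subset of \(\dom(b)\) which contains \(\pi(E)\) and avoids the type \(b\). In each case \(\pi(E)\) determines \(E\).

Call a run \emph{exceptional} if it is a root, is terminal, or has type \(a\) with a tall cell in \(Ea\). There are finitely many of these, since for fixed \(a\) the sets \(Ea\) are disjoint. If \(E\) is not exceptional, then \(Ea\) lies inside an atom which also has the type \(a^{-1}\). So \(Ea\) has a single type and \(\pi(E)=Ea\). In this case \(\pi\) lowers the least depth of a cell in the run. Consequently every forward \(\pi\)-orbit meets the exceptional runs infinitely often. Since \(\pi\) is injective, every run lies on a finite cycle of \(\pi\) through an exceptional run. There are only finitely many such cycles.
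\end{proof}

\begin{remark}
The continuity of the elements of \(G\) is essential. It is the reason that a band can be continued across a buried breakpoint, so that every end is flanked or fixed. Affine interval exchanges, which are discontinuous, can have wandering intervals and still be semi-conjugate to a minimal interval exchange \cite{camelier}.
\end{remark}

\section{The embedding theorems}\label{EmbedSec}

Theorem \ref{Runs} reduces the lengths of the cells to a finite system of linear equations. We now change the height so that this system has rational coefficients.

\begin{proof}[Proof of Theorem \ref{Rational}]
Let \(N\) be the number of runs. Draw an arrow \(E\to E'\) whenever the type of \(E\) is a letter \(a\) and \(E'\subseteq Ea\). A cell of depth \(n\) is determined by the path of \(n\) arrows formed by its run and the runs of its ancestors.

Give a run \(E\) of type \(a\) the weight \(c(E)\), equal to the logarithm of the slope of \(a\) if \(a\) comes from a plain band, and equal to a constant \(M\) otherwise. A directed cycle of runs which involves only plain bands has positive total weight. For if it did not, then following it backward repeatedly from any of its cells would produce infinitely many cells with lengths bounded away from \(0\). There are finitely many simple directed cycles, so we may choose \(M\) so that all of them have positive weight.

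Since there are finitely many runs, Proposition \ref{Forest}(\ref{Prescribe}) provides a \(\varphi\) such that \(h_1=h+\varphi\) satisfies
\[
h_1(xa)-h_1(x)=c(E)
\]
whenever \(x\) lies in a run \(E\) of type \(a\). The increments of \(h_1\) along elements of \(G\) are step functions. Its values lie in the subgroup \(\Lambda\) of \(\R\) generated by the weights and by its values at the roots.

The group \(\Lambda\) is free abelian of finite rank. Send a basis to nearby rational numbers and multiply by a large common denominator. This gives a homomorphism \(\ell:\Lambda\to\Z\) which takes the weight of every simple directed cycle to at least \(N\log(2N)\). Put \(h_2(x)=\ell(h_1(x))\). The increments of \(h_2\) along elements of \(G\) are again step functions.

A path of \(n\) arrows decomposes into at least \((n-N)/N\) simple cycles and fewer than \(N\) further arrows. So the image of its weight under \(\ell\) is at least \(n\log(2N)-C\), for a constant \(C\). There are at most \(N^{n+1}\) such paths. Thus the sum of \(2^{h_2}\) over the cells of depth \(n\) is \(O(2^{-n})\), and \(h_2\) is a height.

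Let \(K\) be the matrix indexed by the runs whose \((E,E')\) entry is \(2^{-\ell(c(E))}\) if \(E\to E'\), and \(0\) otherwise. The same estimate shows that \(K^n\to0\). The vector \(\mu\) of the lengths of the runs in the model of \(h_2\) satisfies \(\mu=K\mu+\nu\), where \(\nu\) records the lengths of the roots and is \(0\) elsewhere. Both \(K\) and \(\nu\) are rational, so \(\mu\) is rational.

Place an endpoint of a root at \(0\). Then all runs have rational endpoints. A run of type \(a\) is mapped onto a union of consecutive runs by an affine map whose slope is a power of \(2\). By induction on depth, all cells have rational endpoints.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Action}]
Apply Theorem \ref{Rational} to \(\cW\), and consider the resulting model with an endpoint of a cell at \(0\). The union of the cells is dense and each cell is mapped affinely, so an element of \(G\) acts trivially in the model exactly when it fixes every cell. Each affine piece of a generator has slope a power of \(2\) and maps a cell onto a cell. It therefore has the form \(z\mapsto2^kz+r\) with \(r\) rational. It follows that the breakpoints are rational as well.

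Rescale by a common denominator. The circle now has integer length, and the generators have integer breakpoints and preserve the dyadic rationals. Conjugating by a dyadic piecewise linear homeomorphism onto the circle of length \(1\) puts them in \(T\).

If \(G\leq\PLoI\), close \(I\) up to a circle with an additional arc on which \(G\) acts trivially, and add this arc to \(\cW\). Form the model as before, delete the additional cell, and rescale. The result is an action on an interval of integer length, which is conjugate into \(F\) in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that \(G\) is nontrivial. Let \(B\) consist of \(0\), \(1\) and the breakpoints of a finite generating set, and let \(Z\) be the closure of \(BG\). Then \(Z\) is nowhere dense and contains the breakpoints of every element of \(G\). So \(G\) permutes the components of \(I\setminus Z\) affinely.

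Suppose that \(p\in B\) is fixed by an element whose right slope at \(p\) is not \(1\). Then \(p\) is not the left endpoint of a component, since that element would have to fix the component pointwise. So there are components arbitrarily near \(p\) on its right, and we may choose one whose orbit accumulates at \(p\) from the right. Let \(\cW\) be the union of the finitely many orbits chosen in this way.

Let \(g\in G\) be nontrivial and let \(q\) be the infimum of the points it moves. Then \(q\in BG\), the element \(g\) fixes \(q\), and its right slope there is not \(1\). Members of \(\cW\) accumulate at \(q\) from the right, and \(g\) moves those which are near \(q\). Hence \(G\) acts faithfully on \(\cW\), and Theorem \ref{Action} embeds it into \(F\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Exceptional}]
Let \(\cW\) be the orbit of any gap. It accumulates at every point of the minimal set, so its cyclic order is dense. Apply Theorem \ref{Action}. Collapsing the closures of all gaps in the original circle, or the closures of the members of \(\cW'\) in the new one, gives in both cases the action of \(G\) on the order completion of \(\cW\). This proves the first assertion.

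For the second, work in the model of Sections \ref{BandSec}--\ref{PingPongSec}, where now no two cells are adjacent. Let \(z_0\) be the right endpoint of a root. Suppose that \(z_i\) is the right endpoint of a cell and the left endpoint of a run. That run is not a root, so its type is a letter \(a_i\). The point \(z_{i+1}=z_ia_i\) has the same two properties, by Theorem \ref{Runs} and because bands agree piecewise with elements of \(G\). Since there are finitely many runs, \(z_i=z_j\) for some \(i<j\). On the right of \(z_i\), the word \(a_i\cdots a_{j-1}\) agrees with an element of \(G\) and lowers the depth of all nearby cells. In the original action, this element stabilizes a gap in \(\cW\) and has a nontrivial germ on the right of that gap. Such a germ is determined by its slope, and the group of these slopes is cyclic by the proof of Lemma \ref{Cyclic}. The left side is symmetric.

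Finally, an element which stabilizes a gap and has no breakpoint in its closure is the identity on a neighborhood of that closure. By the second assertion, the closure of every gap therefore contains a breakpoint of some element of \(G\). So every orbit of gaps has a member whose closure contains a breakpoint of a generator. Distinct gaps have disjoint closures, and the third assertion follows.
\end{proof}

\end{document}
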